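\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{strategy}{Strategy}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\tilde O}
\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\mathbb E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\act}{\mathrm{act}}

\title{Second-Order Bounds for the Maker-Breaker Triangle Game}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In the triangle game of Chv\'atal and Erd\H os (1978), Maker takes one edge of $K_n$ per turn, Breaker takes $q$, and Maker tries to own a triangle. The threshold bias was known to lie between $\sqrt{2n}-O(1)$ and the bound $(\sqrt{8/3}+o(1))\sqrt n$ of Glazik and Srivastav. We show that it lies between
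\[\sqrt{2n}+n^{1/6-o(1)}\quad\text{and}\quad\sqrt{2n}+O(n^{1/4}\sqrt{\ln n}).\]
Thus the leading constant is $\sqrt2$, but the star strategy of Chv\'atal and Erd\H os misses the threshold by a power of $n$. Breaker uses a potential function to make his edges imitate Maker's, together with random edges that thin out the board at dangerous vertices. Maker uses a quadratic potential to gain a head start for her star.
\end{abstract}

\section{Introduction}
A turn of the $(n,q)$-triangle game gives one unclaimed edge of $K_n$ to Maker and then $q$ unclaimed edges to Breaker. Maker wins if her graph ever contains a triangle, and Breaker wins if the board is exhausted first. Additional edges never hurt Breaker. The game is therefore described by its \emph{threshold bias} $q_\triangle(n)$, the least $q$ for which he has a winning strategy.

\subsection{Previous work}
Chv\'atal and Erd\H os~\cite{CE} proved $\sqrt{2n}-O(1)\le q_\triangle(n)\le\lceil2\sqrt n\rceil$. For the lower bound, Maker builds a single star. Once it has $i$ leaves, Breaker spends about $i$ edges per turn between the leaves, so he can claim only about $q^2/2$ edges at the centre in total. Balogh and Samotij~\cite{BS} lowered the upper bound to $(2-1/24)\sqrt n$ with a randomized strategy and gave evidence that the right constant is $\sqrt2$. Glazik and Srivastav~\cite{GS} reached $(\sqrt{8/3}+o(1))\sqrt n$ with a potential on the vertices that keeps all Maker degrees below $q/2$. Bednarska and \L uczak~\cite{BL} found the order of the threshold for every fixed target graph and conjectured that a leading constant always exists.

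Recently L\"uderssen, Nie\ss en and Rathke~\cite{LNR} allowed Breaker to save edges for later turns. The threshold of that game is exactly the star bound $\lceil\sqrt{2n-2}-3/2\rceil$. It remains $\sqrt{2n}+O(1)$ if he may answer at most $q$ threats per turn. For the original game they record the bounds of~\cite{CE} and~\cite{GS} as the best known.

\subsection{Our Contribution}
\begin{theorem}\label{main}
$\sqrt{2n}+n^{1/6-o(1)}\le q_\triangle(n)\le\sqrt{2n}+O(n^{1/4}\sqrt{\ln n})$.
\end{theorem}
In particular, the conjecture of~\cite{BL} holds for the triangle, and the right to save edges is worth a power of $n$. We do not determine the exponent of the second term.

Breaker faces two problems. First, both ends of a Maker edge may become the centre of a star, so his spare edges must serve two vertices at once. This idea is from~\cite{GS}. We implement it with an exponential potential in the tradition of~\cite{ES,Beck82}. Second, degrees may now approach $q$, and an edge between two large stars might create more than $q$ threats. We show that a neighbourhood is either evenly spread, and then largely blocked, or was built in turns that left Breaker room for random edges. The weights that measure this are in the spirit of dense model theorems~\cite{RTTV}.

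Maker's strategy starts from the quadratic potential that Beck used for degree games~\cite{Beck08}. The main new step is to remove the dense spots of Breaker's graph, which would otherwise cancel her advantage. Apart from the standard inequalities of Chernoff, Azuma and Freedman~\cite{Fr}, the proofs are self-contained.

\section{Breaker's strategy}
Let $n$ be large and $V=V(K_n)$. Write $N(u)$ for the Maker neighbourhood of $u$, and $F(u)$ for the set of $x$ with $ux$ unclaimed. A turn in which Maker claims $uw$ is a \emph{hit} at $u$ and at $w$. Its \emph{closing edges at $u$} are the edges $ux$ with $x\in N(w)\cap F(u)$. Breaker wins if he always claims all closing edges.

Vectors are indexed by $V$ and multiplied coordinatewise, and $z_+=\max(z,0)$. Quantities are evaluated at the start of the turn unless we say otherwise. For large absolute constants $C_0,C_1$ put
\[s=\lceil n^{1/4}\sqrt{\ln n}\rceil,\quad r=\lceil\sqrt{2n}\rceil+C_0s,\quad c_1=\tfrac1{20\ln n},\quad c_0=c_1^9,\quad\eta=c_0^{10},\quad\eps=\eta^{C_1}.\]
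The symbol $L$ stands for a quantity $\eta^{-O(1)}$, and $\eps'$ for a quantity $L\eps^{\Omega(1)}$. Both may change from line to line, but their exponents do not depend on $C_1$. Hence we may assume $\eps'\le\eta^2$. The notation $\tO$ hides arbitrary fixed powers of $\ln n$.

\subsection{The potential function}
Suppose that in turn $t$, after Maker's edge $e_t$ and possibly some edges of his own, Breaker is told a number $b_t\in[s,r]$ and claims a \emph{batch} $B_t$ of $b_t$ edges. He may claim further edges afterwards. He wants $B_t$ to resemble $b_t$ copies of $e_t$.

\begin{definition}
A \emph{test} consists of a set $U\subseteq V$, numbers $0<\lambda\le1/100$ and $\Phi_0>0$, and functions $\chi_t$ on the unclaimed edges. The function $\chi_t$ is known at the start of turn $t$, takes values in $[-1,1]$, and vanishes on edges that miss $U$. Except for at most $J$ values of $t$, we require $|\chi_{t+1}(e)-\chi_t(e)|\le\lambda s/r$ for all edges $e$ that remain unclaimed. Summing over the turns played so far, put
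\[S=\sum_t\Big(b_t\chi_t(e_t)-\sum_{e\in B_t}\chi_t(e)\Big),\qquad
\act=\sum_t\Big(b_t[e_t\text{ meets }U]+\sum_{e\in B_t}[e\text{ meets }U]\Big).\]
\end{definition}

\begin{lemma}\label{imit}
Given finitely many tests with $\sum\Phi_0\le1$, Breaker can choose the batches so that every test always satisfies
$S\le20\lambda\,\act+\frac r\lambda(\ln(2/\Phi_0)+J)$.
\end{lemma}
\begin{proof}
The \emph{potential} of a test is $\Phi=\Phi_0\exp(\frac\lambda r(S-20\lambda\,\act)-j)$, where $j$ counts its exceptional turns so far. Summing over the tests, let
\[\Psi(e)=\sum\lambda\Phi\chi(e),\qquad\Gamma(e)=\sum\lambda^2\Phi\,[e\text{ meets }U],\]
and let $\Theta$ be the maximum of $\Psi$ over the unclaimed edges. Breaker takes the $b_t$ available edges with the largest $\Psi+10\Gamma$.

Put $\kappa=b_t/r$, and let $e^*$ attain the maximum $\Theta$ of the next turn. Ignore the changes of $j$ for the moment. By $e^z\le1+z+z^2$, the sum $\sum\Phi$ grows by at most
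\[\kappa\Psi(e_t)-\frac1r\sum_{e\in B_t}(\Psi+10\Gamma)(e)\le\kappa\big(\Theta-\Psi(e^*)-10\Gamma(e^*)\big).\]
For a non-exceptional test, $\Phi\chi(e^*)$ changes by at most $4\lambda\kappa\Phi$. These tests therefore raise $\Psi(e^*)$ by at most $4\kappa\Gamma(e^*)$. An exceptional test raises it by at most $3\lambda\Phi$, but the change of $j$ lowers its potential by at least $\Phi/2$. Altogether, $\sum\Phi+\Theta$ grows by at most $(\kappa-1)(\Theta-\Psi(e^*))\le0$. Since $|\Theta|\le\sum\Phi/100$, we always have $\sum\Phi\le2$.
\end{proof}

\subsection{The detailed strategy}
Each vertex $u$ has a \emph{record} $(d_u,M_u,\tau_u,\pi_u)$, initially $(0,0,0,1)$. Put
\[c_u=1-d_u,\quad A_u=d_u-\tfrac12M_u,\quad\Pi_u=\pi_ue^{-\tau_u},\quad\theta_u=(1-\eta)\min\{1,(1-\pi_u)/c_u\}.\]
The \emph{clock} $d_u$ is a discounted Maker degree in units of $r$. Its part $M_u/2$ comes from evenly spread neighbours. The numbers $\pi_u$ and $e^{-\tau_u}$ are survival probabilities for two kinds of thinning at $u$.

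The next definition divides Breaker's budget into a batch of about $fr$ edges and shares of $\beta_ur$ and $\beta_wr$ edges at the two ends. All rules apply symmetrically to both ends.

\begin{definition}[plan]
When Maker claims $uw$, draw $\vartheta$ uniformly from $[1,2]$ and put $\ell=1-d_u-d_w$. Unless stated otherwise, $\omega_u=1$ and $\varphi_u=\gamma_u=0$.

\emph{Case I: $\min(c_u,c_w)\le\vartheta c_0$.} Put $f=\min(c_u,c_w)/4$. Call the edge \emph{negligible} if $\min(c_u,c_w)\le\vartheta\eta$. An end $u$ with $c_u\le\vartheta c_0$ is \emph{terminal} and has $\beta_u=c_u-f$. Any other end $u$ has $\beta_u=d_w$. It is \emph{idle} with $\omega_u=2\eta$ if the edge is negligible, and \emph{plain} with $\omega_u=\min(1,d_w/c_u)$ otherwise.

\emph{Case II: not Case I, and $\ell\ge\vartheta\eta$.} Both ends are plain, and
\begin{gather*}
\gamma_u=(1-\theta_w)\ell,\qquad f=(1-\theta_u)(1-\theta_w)\ell,\qquad\beta_u=d_w+\theta_u\gamma_u,\\
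\omega_u=1-\theta_w\ell/c_u,\qquad\varphi_u=\min\{1,f/(\omega_u\Pi_u)\}.
\end{gather*}

\emph{Case III: all other hits.} Put $f=10\eta$ and $k_u=A_w-(1-M_u)/2$, so that $k_u+k_w=-\ell>-2\eta$. If $k_w<-2\vartheta\eta$, then $u$ is plain with $\beta_u=d_w$, and $w$ is \emph{completing} with $\beta_w=c_w-f$. If neither $k_u$ nor $k_w$ is that small, both ends are completing and $\beta_u=c_u+k_u-f/2$.
\end{definition}

For a non-negligible Maker edge $wx$, take $\omega_w,\varphi_w$ from the turn in which it was claimed and put
\[N_w(x)=\omega_w,\qquad N'_w(x)=\omega_w(1-\varphi_w),\qquad P_w(x)=\varphi_w.\]
All other entries of these vectors are $0$. The updates below give $\|N_w\|_1\le rd_w$ and $\|N'_w\|_1\le rA_w$. For an end $u$ of the current edge $uw$, define
\[\begin{array}{l|cccc}
&\nu_u&p_u&\mu_u&D_u\\\hline
\text{plain}&N_w&0&d_w&\min(d_w,c_u)\\
\text{completing}&N'_w&P_w&A_w&\min(A_w,(1-M_u)/2)
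\end{array}\]
and $\iota_u=D_u/\mu_u$, with $0/0=1$. For all other vertices, $\nu_u,p_u,D_u,\iota_u$ are $0$. Finally let
\[a_u=\frac1r\sum_{x\in N(w)\cap F(u)}(1-p_u(x)),\qquad
\rho_u=\begin{cases}
\iota_u(d_w-a_u)_++\theta_u\gamma_u+1/r&\text{plain},\\
c_u-c_u^2/2-\iota_ua_u-30\eta&\text{completing},\\
c_u/2&\text{terminal},\\
0&\text{idle}.\end{cases}\]

\begin{definition}[bookkeeping]
For a quantity $Q$ that depends on Maker's move, let $\E_eQ$ be its mean over $\vartheta$ if she claims $e$ in the current turn. The \emph{shadow} of $Q$ in this turn is
\[\widehat Q=\sum_{e\in B_t}\frac{\E_eQ}{r\,\E_ef}.\]
A dot denotes the increment in a turn. Breaker keeps numbers $h_u(x),g_u(x)$, initially $0$ and always cut off at $3$. With $\tilde\pi_u=\max(\pi_u,c_0^2/2)$ and $\bar\pi_x=\max(\pi_x,1/4)$, the \emph{weight} and the \emph{lag} of $x\in F(u)$ are
\[Z_u(x)=\frac{e^{h_u(x)+g_u(x)}}{\tilde\pi_u\bar\pi_x},\qquad y_u(x)=(\tau_u-g_u(x))_+.\]
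Both vanish outside $F(u)$. Let $m_u$ and $m'_u$ be the accumulated shadows of $\dot N_u$ and $\dot N'_u$, and put $X^1_u=N_u-m_u$ and $X^2_u=N'_u-m'_u$. The vector $X^3_u$ starts at $0$ and has increments
\[\dot P_u-\widehat{\dot P_u}+\tfrac1rZ_u(\widehat\nu_u+\widehat p_u-\nu_u-p_u)+\tfrac1rR_u,\]
where $R_u$ is the change of $Z_u$ in Part 2 below minus its conditional expectation.

The vector
\[Y_u(x)=[x\notin F(u)]+h_u(x)+g_u(x)+\tau_u+1/\tilde\pi_u+1/\bar\pi_x\]
is non-decreasing in time and bounded by $L$. A new \emph{epoch} of $u$ starts after Part 4 whenever $Y_u$ has grown by at least $\eps n$ in $\ell_1$-norm during the current epoch. So $u$ has $\tO(1)$ epochs. The \emph{watched vectors} of $u$ are
\[\one,\quad\one_{F(u)},\quad Z_u,\quad y_u,\quad rm_u,\quad rm'_u,\quad(\alpha-y_u)_+\one_{F(u)}\ \ (\alpha\in\eps\mathbb Z\cap[0,1]),\]
and, for each epoch, the growth of $Y_u$ in the elapsed part of that epoch. The \emph{$X^i$-deviation} of an edge is the maximum of $|\ip{X^i_w}y|$ over its two orientations $(u,w)$ and the watched vectors $y$ of $u$.
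\end{definition}

Let $N^-(w)$ consist of those $x\in N(w)$ that had $c_x\le2\eta$ when $wx$ was claimed. For $N^*\in\{N(w),N^-(w)\}$, the \emph{excess} of an unclaimed edge $uw$ is
\[|N^*\cap F(u)|-\sum_{x\in N^*}\big(\pi_x+\eta(1-\pi_x)\big),\]
where $\pi_x$ is taken from the turn in which $wx$ was claimed.

\begin{strategy}\label{strat}
Before the game, give every ordered pair $(u,x)$ an independent hidden label $\xi(u,x)$, uniform in $[0,1]$. In each turn draw the plan and do the following.

\textbf{Part 1: closing edges.} Claim all closing edges.

\textbf{Part 2: random edges.} Treat each end $u$ as follows. If $u$ is completing and $|F(u)|\ge\eps n$, let $T$ consist of the $\lceil\eps n\rceil$ vertices of $F(u)$ with least $g_u$, and put
\[I_u=(c_u^2/2+\eta)r-\ip{p_u}{\one_{F(u)}}.\]
Independently for each $x\in T$, claim $ux$ with probability $I_u/|T|$ if it is still available. Add $I_u/|T|$ to $g_u(x)$.

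Then, whatever the type of $u$, add $\omega_u/r$ to $d_u$, add $2\omega_u\varphi_u/r$ to $M_u$, and multiply $\pi_u$ by $1-2\rho_u/(c_u^2r)$. If $u$ is completing, add $1/r$ to $\tau_u$. Claim all available $ux$ whose label $\xi(u,x)$ exceeds the new $\pi_u$.

\textbf{Part 3: padding.} At each end $u$, claim edges until at least $\beta_ur$ have been claimed there in this turn, or none is left.

\textbf{Part 4: the batch.} Claim $\lceil fr\rceil$ edges according to Lemma~\ref{imit}, for the tests listed in Sections~\ref{sec:deg} and~\ref{sec:shadow}. For all $u$ and all $x$ still in $F(u)$, add $\min(\eps,\widehat\nu_u(x))$ to $h_u(x)$ and $\min(\eps,\widehat p_u(x))$ to $g_u(x)$.

\textbf{Part 5: clean-up.} Use the values after Part 4. For each $i$, claim the $s$ unclaimed edges of largest $X^i$-deviation. For each end $w$ and both sets $N^*$, claim the $s$ unclaimed edges $uw$ of largest excess. For each end $w$, also claim all $uw$ with $|N(w)\cap F(u)|>8\pi_ur$.
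\end{strategy}

Labels are consulted only in Part 2. Hence, given the history, the labels $\xi(u,x)$ of unclaimed edges are independent and uniform in $[0,\pi_u]$.

\subsection{Main results}
Call a turn \emph{regular} if the numbers $\rho_u$ and $I_u$ are non-negative and Strategy~\ref{strat} asks for at most $r+C_2s$ edges, where $C_2$ is a suitable constant.

\begin{theorem}\label{regular}
Against any fixed strategy of Maker, with probability $1-o(1)$ all turns are regular.
\end{theorem}

The proof occupies Section~\ref{sec:analysis}. It yields the upper bound of Theorem~\ref{main}.

\begin{theorem}
Breaker wins the $(n,q)$-triangle game for $q\ge r+C_2s$.
\end{theorem}
\begin{proof}
Otherwise Maker has a deterministic winning strategy. By monotonicity, she also has one if Breaker may claim fewer than $q$ edges. By Theorem~\ref{regular}, some outcome of Breaker's random choices lets him claim all closing edges against it, a contradiction.
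\end{proof}

\section{Analysis}\label{sec:analysis}
\subsection{Outline of the proof}
The batches make the Breaker degree of a vertex keep pace with its clock. They also make Maker's neighbourhoods resemble their shadows. At a completing end $u$, the closing edges then split into two parts. The spread part, together with the $I_u$ random edges, costs about $c_u^2r/2$. The other part costs at most about $\Pi_uA_wr$. Successive sets of closing edges overlap, which leaves room for random edges and drives $\pi_u$ down. A calculation for a single vertex shows that $\Pi_u$ falls fast enough.

The lemmas of this section are proved together by induction on the number of turns, with the process stopped at the first violation. Their assertions hold with probability $1-o(1)$. In particular, we may use the following consequence of Lemma~\ref{collapse} for the turns already played:
\begin{equation}\label{term}
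\pi_u\le c_u/50\quad\text{whenever }c_u\le2c_0.
\end{equation}

\subsection{Degrees and labels}\label{sec:deg}
Inspection of the three cases gives
\begin{equation}\label{shares}
\beta_u+\beta_w+f\le1,\qquad\beta_u+f\ge\omega_uc_u.
\end{equation}
For each vertex $u$ we use the test with $U=\{u\}$, $\chi=1$ on the edges at $u$, $\lambda=s/r$ and $\Phi_0=1/(2n)$.

\begin{lemma}\label{basic}
As long as $F(u)\neq\emptyset$,
\[|F(u)|\le c_u^2r^2/2-sr,\qquad\Pi_u\ge c_u^2/2\ge s/r,\qquad|N(u)|\le6r.\]
At every hit $uw$ we have $\omega_u\ge\pi_w+\eta(1-\pi_w)$. Unless $u$ is idle, also $\omega_u\ge\bar\pi_w$.
\end{lemma}
\begin{proof}
In Case II we have $\ell\le c_uc_w$, so $1-\omega_u\le(1-\eta)\min(c_w,1-\pi_w)$. This is less than $3/4$ because $\pi_w\ge c_w^2/2$. In the other cases, the claims on $\omega_u$ follow from~\eqref{term} or from $\omega_u=1$. There are thus at most $4r$ non-idle hits at $u$. Each idle hit removes $r/2$ edges at $u$, so there are at most $r+1$ of them.

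The test for $u$ has $\act=O(n)$. By Lemma~\ref{imit}, the batches contain at least $\sum fr-O(sr)$ edges at $u$, where the sum runs over the hits at $u$. By Part 3 and~\eqref{shares}, Breaker owns at least
\[\sum\omega_uc_ur-O(sr)\ge(1-c_u^2)r^2/2-O(sr)\]
edges at $u$. For large $C_0$ this gives the bound on $|F(u)|$. It follows that $c_ur\ge\sqrt{2sr}$, so the clock never reaches $1$, and all batches have at least $s$ edges.

Finally, $\rho_u+\frac12c_u^2[u\text{ completing}]\le\omega_uc_u+1/r$ at every hit. Summing gives $\ln(1/\Pi_u)\le\ln(1/c_u^2)+o(1)$.
\end{proof}

\begin{lemma}\label{labels}
Part 5 uses $O(s)$ edges. Every unclaimed edge $uw$ satisfies
\[|N(w)\cap F(u)|\le\min\{rd_w+2s,\ 10\pi_ur\},\]
and at most $10\eta r$ vertices of $N(w)\cap F(u)$ are joined to $w$ by negligible edges.
\end{lemma}
\begin{proof}
Fix a sequence of at most $6r$ distinct vertices $x_i$ with thresholds $\pi_i\in\frac1n\mathbb Z\cap[0,1]$. There are $n^{O(r)}$ such sequences. Say that $u$ fails if, in some initial segment,
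\[\#\{i:\xi(x_i,u)\le\pi_i\}>\sum_i\big(\pi_i+\eta(1-\pi_i)\big)+s/2.\]
By Chernoff's inequality this has probability at most $6re^{-\eta s/2}$, independently for different $u$. By a union bound, every sequence has only $\tO(r/s)$ failing vertices. Rounding thresholds up, we see that only $\tO(r/s)$ unclaimed edges at $w$ ever have excess above $s$.

An excess grows only at hits at $w$, and by at most $1$. If an edge survived with excess $2s$, Part 5 would have claimed $s(s-1)$ edges of excess above $s$, which is too many. So all excesses stay below $2s$. For $N^*=N(w)$, Lemma~\ref{basic} now gives the bound $rd_w+2s$. For $N^*=N^-(w)$, \eqref{term} gives the bound $7\eta r$. At most $2\eta r+1$ other negligible edges meet $w$.

The same union bound applies to the labels $\xi(u,x_i)$ and the event that, for some $\pi\ge s/r$, more than $8\pi r$ of them are at most $\pi$. This event has probability $e^{-\Omega(s)}$, so it occurs for $O(r\ln n/s)=O(s)$ vertices $u$. Hence the last rule of Part 5 uses $O(s)$ edges. Until the next hit at $w$, the set $N(w)\cap F(u)$ only shrinks. Chernoff's inequality for its conditionally uniform labels keeps its size below $10\pi_ur$.
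\end{proof}

\subsection{Maker's moves and their shadows}\label{sec:shadow}
For $\zeta\in\eps\mathbb Z\cap[e^{-5/2},1]$, let $\psi_\zeta(h)=\int_h^\infty(e^{-z}-\zeta)_+\,dz$. A superscript $\circ$ denotes the value at the start of the current epoch of the vertex concerned. For $\|y\|_\infty\le1$ put
\[Q^1_w(y)=\ip{\dot N_w}y,\qquad Q^2_w(y)=\ip{\dot N'_w}y,\qquad Q^3_w(y)=\ip{\dot P_w}y-\tfrac1r\ip{\nu_w+p_w}{Z_w^\circ y}.\]
We monitor the following quantities, where $t$ is the current turn.
\begin{itemize}
\item[(a)] $\sum_{w\in U}\pm Q^i_w(y_w)[t\le t_w]$, for all sets $U$, signs and times $t_w\le n^2$. The vectors $y_w$ are partial sums of a common sequence of at most $\eps^4|U|r$ steps, each of which changes one coordinate by $\pm\eps$.
\item[(b)] $Q^i_w(y)[t>t_0]$, with $U=\{w\}$. Here $y$ is a watched vector of some vertex after Part 4 of turn $t_0$, divided by its bound $L$.
\item[(c)] $\frac1r\ip{\nu_u}{z^\circ}$ and $\frac1r\ip{p_u}{z^\circ}$, with $U=\{u\}$. Here $z$ is $y_u$, $Z_u\psi_\zeta(h_u)$ or $Z_u\psi'_\zeta(h_u)$.
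\end{itemize}

\begin{lemma}\label{shadow}
At all times, every monitored $Q$ satisfies $|\sum_t(Q-\widehat Q)|\le\eps'|U|r$.
\end{lemma}
\begin{proof}
We have $|Q|\le L$, and $Q=0$ if Maker's edge is negligible or misses $U$. Moreover $\E_ef\ge\eta^3$ unless $e$ is certainly negligible. Because of the random thresholds, $\E_ef$ and the probabilities of the cases are Lipschitz functions of the records, with constant $\tO(1)$. So are the formulas for $\omega$ and $\varphi$ within each case. In one turn, a record changes by $\tO(1/r)$, and $N_w,N'_w,P_w$ change in one coordinate. Hence $\E_eQ/\E_ef$ changes by $\tO(1/r)$, except in the $\tO(|U|)$ turns in which an epoch starts or a term is switched on or off.

Thus $\chi(e)=\pm\E_eQ/(L\,\E_ef)$ defines two tests with $\lambda=\eps$. At most $\exp(\eps^3jr)$ quantities have $|U|=j$, so we may take $\Phi_0=\exp(-2\eps^3|U|r)$. As $\act=O(|U|n)$, Lemma~\ref{imit} gives
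\[\Big|\sum_t\Big(f\,\frac{\E_{e_t}Q}{\E_{e_t}f}-\widehat Q\Big)\Big|\le L\eps|U|r.\]
The differences $Q-f\,\E_{e_t}Q/\E_{e_t}f$ form a martingale with at most $6r|U|$ non-zero steps, each bounded by $L$. Azuma's inequality and a union bound finish the proof.
\end{proof}

\begin{lemma}\label{typical}
Let $X\in\{X^1,X^2,X^3\}$.
\begin{itemize}
\item[(i)] Let $y(t)$ be any sequence of vectors with $y(0)=0$, $\|y(t)\|_\infty\le L$ and $\sum_t\|y(t+1)-y(t)\|_1=K$. Only $\tO(K/r)$ vertices $w$ have $|\ip{X_w(t)}{y(t)}|>\eps'r$ for some $t$.
\item[(ii)] Every unclaimed edge has $X$-deviation at most $\eps'r$.
\item[(iii)] Lemma~\ref{shadow} remains true with the superscripts $\circ$ removed.
\end{itemize}
\end{lemma}
\begin{proof}
The definitions give $0\le m_w,m'_w\le L/r$, $\|X_w\|_1\le Lr$ and $\|X_w\|_\infty=\tO(1)$. We first treat $X^1$ and $X^2$.

(i) Scale $y$ to sup-norm at most $1$. Follow it by a vector that moves a coordinate by $\pm\eps$ whenever that coordinate is $\eps$ away from its true value. This takes at most $K/\eps$ steps and changes the inner products by at most $L\eps r$. Let $U$ be the set of offending vertices. If $K/\eps\le\eps^4|U|r$, then their times and signs define a quantity of type (a). For a suitable $\eps'$ this contradicts Lemma~\ref{shadow}.

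(ii) Evaluate deviations after Part 4. Part 5 changes them by only $\tO(s)$. In one turn, the watched vectors of all vertices together change by $\tO(r)$ in $\ell_1$-norm. Choose $\kappa=\eps'r$ to be three times the larger of the bounds in (i) and in Lemma~\ref{shadow} for type (b), after undoing the scaling.

Suppose that an edge with deviation above $10\kappa$ survives turn $t$. For $0\le j\le10$, let $t_j<t$ be the last turn after which all surviving edges have deviation at most $j\kappa$. In each turn of $(t_j,t]$, Breaker claimed $s$ edges of deviation above $j\kappa$. Each of them had deviation at most $(j-1)\kappa$ at time $t_{j-1}$. By the quantities of type (b), each of them satisfies
\[|\ip{X_w(t')}{y(t')-y(t_{j-1})}|>\kappa/2\]
for some $t'\le t$ and some watched vector $y$ of its other end. By (i), there are $\tO(t-t_{j-1})$ such edges. Therefore $t-t_j\le\tO(1/s)(t-t_{j-1})$. Since $t\le n^2$, this gives $t-t_{10}<1$, a contradiction.

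(iii) For unclaimed $uw$, part (ii) for $X^1$ gives
\[\ip{N_w}{Y_u-Y_u^\circ}\le\ip{m_w}{Y_u-Y_u^\circ}+\eps'r\le\eps'r.\]
We have $\nu_u+p_u\le4N_w$, and every frozen vector differs from its current value by at most $L(Y_u-Y_u^\circ)$. Removing $\circ$ thus changes $Q$ by at most $\eps'$ on every unclaimed edge. The sum of $Q$ and the sum of its shadows both change by at most $\eps'|U|r$.

For $X^3$, use (iii) in place of Lemma~\ref{shadow}. The remaining terms $\frac1r\ip{R_w}{y_w}$, $w\in U$, form a martingale when the edges are exposed one at a time. Its steps are at most $L/r$ and its total conditional variance is at most $L|U|$. By Freedman's inequality it stays below $\eps'|U|r$ for all quantities of types (a) and (b). The proofs of (i) and (ii) now apply to $X^3$.
\end{proof}

\subsection{The weights}
We first check that Part 4 wastes little of the shadows. Fix $u$ and a turn. Let $S$ be the set of $w$ with $uw$ in the batch, and $T'$ the set on which $\widehat\nu_u+\widehat p_u>\eps$. Since $\widehat\nu_u+\widehat p_u\le\frac Lr\sum_{w\in S}N_w$, we have $|T'|=\tO(|S|)$. By Lemma~\ref{typical}(i), all but $\tO(|S|/r)$ vertices $w$ satisfy $\ip{N_w}{\one_{T'}}\le\eps'r$. The shadows therefore have mass at most $\eps'|S|$ on $T'$, and these masses sum to at most $\eps'n$ over the game. At most $2\eps n$ more is lost in the turns in which the edges $ux$ are claimed.

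So, apart from the cut-off at $3$, all but $\eps'n$ of the shadow mass on $F(u)$ is added to $h_u$ and $g_u$. Their increments are $O(\eps)$ and have total mass $O(n)$. Second-order terms in the expansions below therefore sum to at most $\eps'n$.

\begin{lemma}\label{weights}
Let $y_u^*(x)$ be the lag of $x$, frozen at its last value when $ux$ is claimed. Then $\|y^*_u\|_1\le\eps'n$, and
\begin{equation}\label{dom}
\tfrac1rZ_u+P_u\le\tfrac1r\one+X^3_u+e_u\quad\text{for some }e_u\ge0\text{ with }\|e_u\|_1\le\eps'r.
\end{equation}
At a hit $uw$ with $u$ plain or completing, $\ip{p_u}{\one_{F(u)}}\le(c_u^2/2+\eta)r$ and
\begin{equation}\label{heads}
\ip{\nu_u}{Z_u}\le(\mu_u+\eps')r,\qquad a_u\le\tfrac1r\Pi_u\ip{\nu_u}{Z_ue^{-h_u}}+10\eta+\eps'\le\Pi_u\mu_u+11\eta.
\end{equation}
\end{lemma}
\begin{proof}
To bound the lag, we use~\eqref{dom} for earlier turns only in the weak form $\|e_w\|_1\le\eta^2r$. Errors therefore do not accumulate. With Lemma~\ref{typical}(ii), it shows that every watched vector $z$ of $u$ with $0\le z\le\alpha$ satisfies
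\begin{equation}\label{spread}
\ip{P_w}z\le\|z\|_1/r+\alpha\eta^2r+\eps'r.
\end{equation}
Taking $z=\one_{F(u)}$ gives the bound on $\ip{p_u}{\one_{F(u)}}$, so $I_u\ge0$.

At a completing hit, let $\alpha$ be the least lag on $T$, rounded down to a multiple of $\eps$. Expand $\frac12\|y_u^*\|_2^2$ turn by turn. By Lemma~\ref{typical}(iii), we may replace the shadow of $\ip{p_u}{y_u}$ by the quantity itself. This gives
\[\tfrac12\|y_u^*\|_2^2\le\eps'n+\sum_{\text{completing hits}}\Big(\tfrac1r\|y_u\|_1-\ip{p_u}{y_u}-\alpha I_u\Big).\]
If $|F(u)|<\eps n$, the last term is absent and the summand is at most $\eps r$. Otherwise, \eqref{spread} and Lemma~\ref{basic} give
\begin{align*}
\ip{p_u}{y_u}+\alpha I_u&\ge\alpha\big(|F(u)|/r+\eta r\big)-\ip{p_u}{(\alpha-y_u)_+\one_{F(u)}}\\
&\ge\tfrac1r\|\min(y_u,\alpha)\|_1-\eps'r\ \ge\ \tfrac1r\|y_u\|_1-\eps'r.
\end{align*}
The last step uses $y_u\le\alpha+\eps$ outside $T$. There are at most $r$ completing hits, so Cauchy--Schwarz gives $\|y_u^*\|_1\le\eps'n$.

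For~\eqref{dom}, compare the increments of the two sides at a coordinate $x$.
\begin{itemize}
\item The term $\dot P_u$ occurs on both sides.
\item A closing edge loses its weight $Z_u(x)\ge Z_u(x)(\nu_u+p_u)(x)$.
\item In Part 2 the expected change of $Z_u(x)$ is at most $0$.
\item A batch edge loses its weight, and $r\widehat{\dot P_u}(x)\le Z_u(x)+Ly_u(x)$. This holds because $\varphi_u\le f/(\Pi_u\bar\pi_x)$, and $\varphi_u=0$ unless $c_u>c_0$.
\item A surviving edge gains at most $Z_u(x)(\widehat\nu_u+\widehat p_u)(x)$ in Part 4, up to second-order terms.
\end{itemize}
All other events only decrease $Z_u$. The bound on $y_u^*$ now gives~\eqref{dom}.

For~\eqref{heads}, let $m=m_w$ if $u$ is plain and $m=m'_w$ if $u$ is completing. Lemma~\ref{typical}(ii) and~\eqref{dom} give
\[\ip{\nu_u}{Z_u}\le\ip m{Z_u}+\eps'r\le\ip m\one+\eps'r\le\|\nu_u\|_1+\eps'r.\]
If $x\in F(u)$ and $wx$ is a non-negligible Maker edge, then Lemma~\ref{basic} gives
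\[1-p_u(x)\le\nu_u(x)/\bar\pi_x\le\nu_u(x)\big(\Pi_uZ_u(x)e^{-h_u(x)}+Ly_u(x)\big).\]
Moreover $\ip{N_w}{y_u}\le\ip{m_w}{y_u}+\eps'r\le\eps'r$. Negligible edges contribute at most $10\eta$ to $a_u$ by Lemma~\ref{labels}.
\end{proof}

The next lemma expresses the overlap between successive sets of closing edges. Its sums run over the hits at $u$.

\begin{lemma}\label{overlap}
Let $H=\frac2r\sum D_u$. While $c_u\ge c_0$ and $H\le2$,
\[\frac2r\sum\frac{\iota_ua_u}{\Pi_u}\le1-e^{-H}+O(c_0^8).\]
\end{lemma}
\begin{proof}
Take $\zeta$ within $\eps$ of $e^{-H}$ and put $\psi=\psi_\zeta$. The sum $\sum_xZ_u(x)\psi(h_u(x))$ is non-negative and starts below $n\psi(0)$. Part 1 lowers it by at least $\ip{\nu_u+p_u}{Z_u\psi(h_u)}$. Part 2 does not raise it in expectation, and its total fluctuation is at most $\eps'n$ by Freedman's inequality. Up to a total error $\eps'n$, Part 4 raises it by at most
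\[\ip{\widehat\nu_u+\widehat p_u}{Z_u\psi(h_u)}+\ip{\widehat\nu_u}{Z_u\psi'(h_u)}.\]
The cut-off does no harm, since $\psi'=0$ on $[5/2,\infty)$. By Lemma~\ref{typical}(iii) we may remove the hats, and so
\[\sum\ip{\nu_u}{Z_u(e^{-h_u}-\zeta)_+}\le n(1-\zeta+\zeta\ln\zeta)+\eps'n.\]
By~\eqref{heads}, $\iota_u\le1$ and $\Pi_u\ge c_0^2/2$,
\[\iota_ua_u/\Pi_u\le\tfrac1r\ip{\nu_u}{Z_u(e^{-h_u}-\zeta)_+}+\zeta D_u+O(c_0^8).\]
Since $2n\le r^2$, the sum in the lemma is at most $1-\zeta+\zeta\ln\zeta+\zeta H+O(c_0^8)$.
\end{proof}

\subsection{The evolution of a single vertex}
Fix $u$ and drop the index. Put
\[G=1-M-c^2e^\tau,\qquad\Delta=c^2e^\tau(1/\pi-1),\qquad E=G-\Delta=1-M-c^2/\Pi.\]

\begin{lemma}\label{single}
Up to the first time that $c\le2c_0$, we have $\Delta\ge G^2/8-O(c_0^8)$ and
\[2c-c^2-\Pi(1-M)\ge\frac\Pi c\Big(\frac{c^2d^3}8-O(c_0^8)\Big).\]
\end{lemma}
\begin{proof}
We multiply all increments by $r$ and omit errors $O(c_0^8)$. As there are at most $6r$ hits, the accumulated errors are $O(c_0^8)$ as well.

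At a plain or idle hit, $\omega c=D+\gamma$ and $\rho=D-\iota a+\theta\gamma$. Since $1-\theta\le\pi+\eta$ and $ce^\tau\le ce^d\le1$, we also have $\omega\varphi=(1-\theta)\gamma/\Pi$. At every hit, the increment of $c^2/\Pi$ is
\[(-2\omega c+2\rho+c^2[\text{completing}])/\Pi.\]
In all cases it follows that $\dot E=2\iota a/\Pi$. Lemma~\ref{overlap} therefore gives $E\le1-e^{-H}$ as long as $H\le2$.

At a plain or idle hit,
\[\dot G=2e^\tau(D+\gamma)-2(1-\theta)\gamma/\Pi\ge2D=\dot H.\]
At a completing hit,
\[\dot G=e^\tau(2c-c^2)\ge1-d^2,\qquad\dot H-\dot G\le1-M-e^\tau(2c-c^2)\le G-2cd.\]
In particular $G$ is non-decreasing, and $0\le G\le1-c^2$.

Let $d\le1/2$. The function $(G-2cd)/G^2$ increases for $G\le4cd$, and $1-c^2\le4cd$. Evaluating it at $G=1-c^2$ gives
\begin{equation}\label{early}
G-2cd\le\frac{G^2}{(1+c)^2}\le\frac35G^2(1-d^2).
\end{equation}
So the completing hits with $d\le1/2$ contribute at most $\int\frac35G^2\,dG$ to $H-G$. Hence
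\[H\le G+\frac{G^3}5+\int_{\min(c,1/2)}^{1/2}\big(G-2z(1-z)\big)_+\,dz.\]
The integral is at most $\max_{z\le1/2}(Gz-z^2+\frac23z^3)\le\max_z(Gz-\frac23z^2)=\frac38G^2$. In particular $H<2$. If $d\le2/3$, the integral is at most $\frac16(G-\frac49)_+\le\frac3{32}G^2$.

For $0\le\kappa\le1/4$, factoring $1-G+\kappa G^2$ shows that
\[-\ln(1-G+\kappa G^2)\ge G+(\tfrac12-\kappa)G^2+(\tfrac13-\kappa)G^3.\]
The right side is at least $H$ for $\kappa=1/8$, and also for $\kappa=1/4$ if $d\le2/3$. For these $\kappa$ we obtain $\Delta=G-E\ge G-1+e^{-H}\ge\kappa G^2$.

Finally,
\[2c-c^2-\Pi(1-M)=\frac\Pi c\big[(1+d)\Delta+2dc^2e^\tau-cG\big].\]
If $d\ge2/3$, the bracket is at least $\frac5{24}G^2+\frac43c^2-cG\ge\frac2{15}c^2$. If $d\le2/3$, then $cG-2dc^2\le G^2/4$. This follows from~\eqref{early} for $d\le1/2$, and from $cG\le G^2/4+c^2$ otherwise. So the bracket is at least $dG^2/4$. It is also at least $dc^2$ when $G\le cd$. Either way it is at least $c^2d^3/4$.
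\end{proof}

\begin{lemma}\label{collapse}
Assertion~\eqref{term} holds.
\end{lemma}
\begin{proof}
We claim that $G\ge c_1^4$ when $c$ first drops to $c_1$. Suppose not, and consider the hits with $c\in[c_1,2c_1]$. There $G\le2c_1^4$, and so $1-\pi\le\Delta/c^2\le3c_1^2$.

The previous proof gives $r\dot G\ge\omega c-\gamma-O(c_0^8)$, while $\frac1r\sum\omega c=(\frac32+o(1))c_1^2$. Thus $\frac1r\sum\gamma\ge1.4c_1^2$. Since $\rho\ge\theta\gamma$, each hit raises $\ln(1-\pi)$ by at least $1.8\gamma/(c^3r)$. The total gain exceeds $1/(4c_1)=5\ln n$. But the first non-idle hit at $u$ is plain, so $1-\pi\ge1/r^2$ from then on. This contradiction proves the claim.

By Lemma~\ref{single}, $\Delta\ge c_1^8/9$ when $c$ first drops to $2c_0$. At that time $\pi\le c^2e^\tau/\Delta\le c_0/100$. This gives~\eqref{term} while $c\ge c_0/2$. Once $c\le c_0$, the vertex is terminal at every hit, and $\pi$ and $c$ are multiplied by the same factor $1-1/(cr)$.
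\end{proof}

\begin{proof}[Proof of Theorem~\ref{regular}]
We have $I_u\ge0$ by Lemma~\ref{weights}. At a completing end, \eqref{heads} gives
\[2\rho_u\ge2c_u-c_u^2-\Pi_u(1-M_u)-82\eta.\]
Here $c_u>c_0$ and $d_u\ge c_w-2\eta\ge c_0/2$. So $\rho_u>0$, by Lemma~\ref{single} if $c_u>2c_0$ and by~\eqref{term} otherwise.

By Lemma~\ref{basic}, the labels remove at most $\rho_ur$ edges at $u$ in expectation. By Chernoff's inequality, Part 2 exceeds its expectation by $O(s)$ at most. It remains to compare the expected cost of Parts 1 and 2 at $u$ with $\beta_ur$.

At a plain or idle end, Lemma~\ref{labels} bounds the cost by $(d_w+\theta_u\gamma_u)r+O(s)=\beta_ur+O(s)$. At a terminal end, Lemma~\ref{labels} and~\eqref{term} bound it by $(c_u/5+c_u/2)r\le\beta_ur$. At a completing end, the cost divided by $r$ is at most
\[c_u^2/2+\eta+a_u+\rho_u=c_u+(1-\iota_u)a_u-29\eta\le c_u+(k_u)_+-18\eta,\]
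where we used~\eqref{heads} and $(1-\iota_u)A_w=(k_u)_+$. If the other end is plain, then $k_u<0$ and $\beta_u=c_u-10\eta$. Otherwise $k_u\ge-4\eta$ and $\beta_u=c_u+k_u-5\eta$. In both cases the share suffices.

By~\eqref{shares} and Lemma~\ref{labels}, the turn uses at most $r+O(s)$ edges.
\end{proof}

\section{Maker's strategy}
From the previous notation we keep only $N(v)$, $F(v)$ and $\tO$. The lower bound of Theorem~\ref{main} follows from the next theorem.

\begin{theorem}\label{maker}
Fix $\delta\in(0,1/100)$. For large $n$, Maker wins with $q=\lceil\sqrt{2n}+n^{1/6-6\delta}\rceil$.
\end{theorem}

Put $\Lambda=n^\delta$, $K=\ln^2n$ and
\[H=n^{2/3}\Lambda^{-4},\quad R=H/\Lambda,\quad m=\lceil100H^2/q\rceil,\quad D=\lceil\Lambda^2m/q\rceil,\quad W=\sqrt R/K.\]
Then $q^2/2-n$, $D^2$ and $q$ are all $o(R)$. Moreover $W\ge\Lambda^2D$ and $m\ge\Lambda H$.

Until her final attack, Maker plays inside a growing set $S$ with $|S|=\tO(m)$, and she keeps all her degrees at most $D$. A vertex of Maker degree $D$ is \emph{full}. Let $Y=V\setminus S$, and let $B$ be Breaker's graph. The \emph{surplus} and the \emph{score} of $v\in S$ are
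\[x(v)=q|N(v)|-\deg_B(v),\qquad\sigma(v)=x(v)-|F(v)\cap S|-e_B(N(v),Y)/W.\]
Positions are evaluated with Maker to move. Put $\mathcal P=\sum_{v\in S}x(v)_+$. Each turn gives $2q$ to $\sum_Sx$, and each Breaker edge takes away its number of ends in $S$. Hence
\begin{equation}\label{outside}
\text{at most $\mathcal P$ edges of $B$ meet $Y$.}
\end{equation}

\subsection{The final attack}
\begin{lemma}\label{attack}
Suppose that $B[Y]$ is the union of a graph of maximum degree at most $\Delta$ and at most $E$ further edges. If some $v\in S$ has $\sigma(v)\ge K(\Delta+\sqrt E+R)$, then Maker wins.
\end{lemma}
\begin{proof}
Obtain $Y'$ from $F(v)\cap Y$ by deleting the at most $2\sqrt E$ vertices that meet more than $\sqrt E$ further edges. Then $B[Y']$ has maximum degree at most $\Delta'=\Delta+\sqrt E$. Put $d=|N(v)|$, $e=e_B(N(v),Y)$ and $J=q+\frac32-d$. The definition of the score gives
\[Q:=|Y'|-J^2/2\ge\sigma(v)/2+e/W.\]
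So $\Delta'$, $q$ and $e/\sqrt Q$ are all $O(Q/K)$.

Maker completes a triangle whenever she can. Otherwise she claims a uniformly random unclaimed edge from $v$ to $Y'$. Let $m_i$ be the number of such edges after $i$ turns. If she cannot win at that point, Breaker owns all $\binom i2+id$ new pairs inside her neighbourhood of $v$. If $b_i$ of them were his before the attack, then
\begin{equation}\label{count}
m_i\ge|Y'|-i-\Big(iq-\binom i2-id+b_i\Big)=\frac{(J-i)^2}2+Q-b_i.
\end{equation}

Let $\Sigma_i=\sum_{j<i}1/m_j$. Suppose that a vertex has $k$ neighbours in $Y'$ in the initial Breaker graph, and that $C_i$ of them are among the first $i$ new leaves. Then $\exp(C_i-2k\Sigma_i)$ is a supermartingale. So with positive probability, $C_i\le2k\Sigma_i+2\ln n$ for all vertices and all $i$.

On this event we show by induction that $m_i\ge((J-i)^2+Q)/4$. The earlier cases give $i=O(q)$ and $\Sigma_j=O(1/(\sqrt Q+(J-j)_+))$ for $j\le i$. Hence
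\[b_i=O\Big(\Delta'\ln n+\frac{\Delta'(i-J)_+}{\sqrt Q}+q\ln n+\frac e{\sqrt Q}\Big)=o\big(Q+(J-i)^2\big),\]
and~\eqref{count} completes the induction. So the attack never runs out of edges, and it must end with a triangle. Thus no strategy of Breaker wins, and Maker has a winning strategy.
\end{proof}

\begin{lemma}\label{full}
Either Maker can win, or $\mathcal P\le\Lambda m^2$ and at most $4\mathcal P/(\Lambda^2m)$ vertices are full.
\end{lemma}
\begin{proof}
By~\eqref{outside}, $\sum_ve_B(N(v),Y)/W\le D\mathcal P/W\le\mathcal P/\Lambda^2$, and Lemma~\ref{attack} can be used with $\Delta=0$ and $E=\mathcal P$. If $\mathcal P>\Lambda m^2$, the scores of the vertices of positive surplus sum to at least $\mathcal P/2$. One of them is at least $\mathcal P/(2|S|)\ge K(\sqrt{\mathcal P}+R)$, so Maker wins.

Otherwise we may assume that all scores are below $Dq/3$. A full vertex $v$ has
\[\sigma(v)\ge Dq-|S|-e_B(v,Y)-e_B(N(v),Y)/W.\]
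The last two quantities therefore add up to at least $Dq/2$. Their sum over all $v$ is at most $2\mathcal P$.
\end{proof}

\subsection{Creating a surplus}
\begin{lemma}\label{start}
Maker can reach a position with $|S|=m$ and $\mathcal P\ge Hm/300$.
\end{lemma}
\begin{proof}
Fix $S$ of size $m$. Some of its vertices will be discarded. An unclaimed edge is \emph{live} if both ends lie in $S$ and are not discarded. A Breaker edge is \emph{wasted} if it was not live when he claimed it. Define $z(v)$ like $x(v)$, but ignoring wasted edges. If $w$ edges have been wasted, then $\sum_Sz=2w$.

A vertex is \emph{ordinary} until $|z(v)|\ge H$ at the end of a turn. If $z(v)$ is then negative, $v$ is discarded. Otherwise it becomes a \emph{top} vertex for good, and it is discarded once it is full. Ordinary vertices are never full. Maker claims a live edge with as many top ends as possible. Among these she maximizes the sum of $z$ over the ordinary ends. She stops when $\sum z_+\ge Hm/100$.

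Suppose that she has not stopped after $\lfloor m^2/(4q)\rfloor$ turns. By her rule, the sum of $z$ over the top vertices never decreases, and each new top vertex adds at least $H$. So there are at most $m/100$ top vertices. Since $\sum z\ge0$, at most $m/100$ other vertices are discarded. In particular, live edges are always available. At most $m^2/(50q)$ Maker edges have a top end, because $q|N(v)|\le z(v)+m$.

Call a Breaker edge \emph{off} if it is wasted or has fewer top ends than Maker's edge of the same turn. Each off edge raises $w$ or the sum over the top vertices, so there are at most $Hm/50$ of them.

Let $\Phi=\sum_Sz(v)^2$, with each term frozen when its vertex ceases to be ordinary. Then $\Phi\le m(H+q)^2\le2H^2m$. In each turn, pair every Breaker edge with one of the $q$ units that Maker's edge gives to its ends. The linear term in the increment of $\Phi$ is then non-negative, apart from a loss of at most $8H$ per off edge. If Maker's edge has two ordinary ends, their values grow by at least $q$ together, so the quadratic term is at least $q^2/2$. Therefore
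\[\Phi\ge0.11m^2q-H^2m\ge10H^2m,\]
a contradiction.

So Maker stops. At that time at most $H/\Lambda$ vertices are full, since they have $z\ge Dq-m$. A wasted edge can have two ends with $z>0$ only if one of them is full. Hence $\mathcal P\ge\sum z_+-w-Hm/\Lambda\ge\frac12\sum z_+-Hm/\Lambda$.
\end{proof}

\subsection{Removing dense spots}
\begin{lemma}\label{pass}
From a position with $\mathcal P=P\ge Hm/300$, Maker can win or reach a position with $\mathcal P\ge\Lambda P$. In doing so she enlarges $S$ by a factor $O(K^2)$.
\end{lemma}
\begin{proof}
Maker stops as soon as $\mathcal P\ge\Lambda P$, so assume that this never happens. By~\eqref{outside} and Lemma~\ref{full}, we may assume that at most $\Lambda P$ edges of $B$ meet $Y$ and that at most $c=4P/(\Lambda m)$ vertices are full.

To \emph{clear} a set $U\subseteq S$, Maker claims edges between $U$ and $S$ without a full end until none is left, taking those inside $U$ first. Suppose that Breaker meanwhile claims $E$ edges that miss $U$. Then $\sum_Ux$ grows by at least $E-c|U|$. Indeed, a Breaker edge has more ends in $U$ than Maker's edge of that turn only if it lies inside $U$ and has a full end.

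Maker first clears the set $U_0$ of vertices of positive surplus. With the corresponding $E$, put $h_0=(P+E)/(2|U_0|)$. Then $H=\tO(h_0)$ and $c=\tO(h_0/\Lambda)$, and
\[\sum_{U_0}\sigma\ge P+E-3c|S|-D\Lambda P/W\ge h_0|U_0|.\]
Also $B[Y]$ has at most $P+E=2h_0|U_0|$ edges. Maker will claim no more edges inside $U_0$.

Order $U_0$ at random and bisect it repeatedly into blocks. By Chernoff's inequality, we can fix an order in which every vertex of every block $U$ has at most $K(D|U|/|U_0|+1)$ Maker neighbours in $U$. Maker now constructs nested blocks $U_j$ and non-decreasing numbers $h_j$ with two properties:
\begin{itemize}
\item the average score on $U_j$ is at least $(1-j/K)h_j$;
\item $B[Y]$ is the union of a graph of maximum degree at most $jh_j/K^2$ and at most $2h_j|U_j|$ further edges.
\end{itemize}
After $O(\ln n)$ steps we have $|U_j|\le h_j/K^3$, and then Lemma~\ref{attack} applies to a vertex of $U_j$.

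Suppose that $|U_j|>h_j/K^3$. Let $U=U_{j+1}$ be the half of $U_j$ with the larger average score. Let $Z$ be the set of vertices of $Y$ that meet more than $h_j/K^2$ further edges, so that $|Z|\le4K^2|U_j|$. Maker adds $Z$ to $S$ and clears $U$. All her new edges join $U$ to $Z$. With the new $E$, put $h_{j+1}=h_j+E/(2|U|)$. The second property is then preserved.

The sum $\sum_Ux$ grows by at least $E-c|U|$, and at most $c(|U|+|Z|)$ edges between $U$ and $Z$ remain unclaimed. It remains to count the new paths $vab$ with $v\in U$, $a\in N(v)$, $b\in Y$ and $ab\in B$.
\begin{itemize}
\item If $ab$ is new and $a\notin U$, there are at most $DE$ paths.
\item If $ab$ is new and $a\in U$, there are at most $\Lambda PK(D|U|/|U_0|+1)=\tO(\Lambda Dh_0|U|)$ paths. Here we used $|U_0|\le D|U|$, which follows from $H=\tO(|U|)$.
\item If $ab$ is old, then $a\in Z$, and $ab$ lay inside the previous $Y$. There are $\tO(Dh_j|U|)$ such paths.
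\end{itemize}
Since $W\ge\Lambda^2D$, the average score on $U$ grows by at least $E/|U|-\tO(h_{j+1}/\Lambda)$. This preserves the first property. In total, $S$ grows by $O(K^2|U_0|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{maker}]
Maker applies Lemma~\ref{start} and then Lemma~\ref{pass} repeatedly. After $O(1/\delta)$ applications she has won, or $\mathcal P>\Lambda m^2$ and she wins by Lemma~\ref{full}. As the number of applications is bounded, $|S|=\tO(m)$ throughout.
\end{proof}

\section{Open Questions}
Theorem~\ref{main} leaves the exponent of $q_\triangle(n)-\sqrt{2n}$ between $1/6$ and $1/4$. We expect $1/6$, for the following heuristic reason. On a graph of typical Maker degree $d$, surpluses fluctuate by about $q\sqrt d$. But each vertex also receives about $d^2$ closing edges from hits at its neighbours, which Strategy~\ref{strat} does not exploit. The two terms balance at $d\approx q^{2/3}$, and this corresponds to $n^{1/6}$ in the bias. It would also be interesting to know whether batches that imitate Maker determine the leading constant for longer cycles.

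\section{Appendix}
\subsection{List of variables in Sections 2 and 3}
\begin{itemize}
\item $r,s$: nominal bias and size of the slack per turn.
\item $c_1\gg c_0\gg\eta\gg\eps$: negative powers of $\ln n$.
\item $d_u,c_u$: clock and remaining time of $u$.
\item $M_u/2,A_u$: spread and remaining parts of the clock.
\item $\pi_u,e^{-\tau_u},\Pi_u$: survival probabilities under labels, under completion, and under both.
\item $f,\beta_u,\rho_u$: batch, share and label deletions of a turn, in units of $r$.
\item $\omega_u,\varphi_u$: weight of a hit and its spread fraction.
\item $Z_u,y_u$: weights and lags of the unclaimed edges at $u$.
\item $X^1,X^2,X^3$: accumulated differences between Maker's moves and their shadows.
\end{itemize}
\end{document}
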